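\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}

\title{Joints in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Szemer\'edi--Trotter theorem for every Carnot group over a field of characteristic zero. If the group has homogeneous dimension $Q$, then $N$ lines parallel to its generators form $O(N^{Q/(Q-1)+\epsilon})$ joints. This is the exponent of the joints theorem with the dimension replaced by $Q$, and it is optimal for groups defined over the rationals. The Heisenberg group gives the Szemer\'edi--Trotter theorem, up to the $\epsilon$. Unitriangular groups give an incidence bound with optimal exponents for complete flags in every dimension. The proof is a multiscale induction on the dimension of the group. It needs no separation hypothesis, because a nonzero Lie bracket forces the scales of a rich configuration to be regularly distributed.
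\end{abstract}

\maketitle

\section{Introduction}

The joints theorem of Guth and Katz~\cite{GK}, as extended in~\cite{KSS,Qui}, says that $N$ curves of bounded degree in $d$ dimensions form $O(N^{d/(d-1)})$ joints. Tidor, Yu, and Zhao~\cite{TYZ} proved the corresponding bound for varieties of every dimension. These theorems use only the tangent spaces at a joint, and they hold over all fields.

The following theorem is of a different nature, since it fails over finite fields. It is due to Szemer\'edi and Trotter~\cite{ST} over $\RR$ and to T\'oth~\cite{Toth} over $\CC$ (see also~\cite{Zahl}). Algebraic proofs, which also cover large characteristic, were recently found by Lewko~\cite{Lew} and by Miao and Xie~\cite{MX}. In this paper $\FF$ is any field of characteristic zero.

\begin{theorem}\label{thm:ST}
There are $O((N_1N_2)^{2/3}+N_1+N_2)$ incidences between $N_1$ points and $N_2$ lines in $\FF^2$.
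\end{theorem}

An incidence is a point of the three-dimensional variety of point-line flags. It lies on two curves there, obtained by moving either the point or the line. The two tangent directions do not span, but together with their Lie bracket they do. For $N_1=N_2$, the exponent $4/3$ is what the joints theorem would give in dimension four. In other words, the bracket counts twice.

We show that this is a general phenomenon: a bracket of length $j$ counts $j$ times. Here is the case of flags in three-space.

\begin{theorem}\label{thm:P3}
Consider a set of triples $(p,\ell,\pi)$, where $p$ is a point, $\ell$ a line, and $\pi$ a plane in $\FF^3$, with $p\in\ell\subset\pi$. Suppose that at most $N$ pairs of each of the kinds $(p,\ell)$, $(p,\pi)$, $(\ell,\pi)$ occur. Then there are $O_\epsilon(N^{10/9+\epsilon})$ triples, for every $\epsilon>0$.
\end{theorem}

The exponent $10/9$ is optimal. These flags form a six-dimensional variety, and the set of all flags over a finite field has size about $N^{6/5}$.

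\subsection{Carnot groups}

A \emph{Carnot algebra} is a finite-dimensional graded Lie algebra $\g=\g_1\oplus\dots\oplus\g_r$ that is generated by $\g_1$. The Baker--Campbell--Hausdorff formula makes it into a \emph{Carnot group} $G=\exp\g$. Its \emph{homogeneous dimension} is
\[
Q=\sum_j j\dim\g_j .
\]
Fix a basis $X_1,\dots,X_m$ of $\g_1$, and let $U_i=\exp(\FF X_i)$. A \emph{line in direction $i$} is a coset $\omega U_i$. A \emph{joint} of a set of lines is a point that lies on a line of the set in each of the $m$ directions. In this section we assume $m\ge2$, and constants may depend on $G$ and on the basis.

\begin{theorem}[Joints in Carnot groups]\label{thm:joints}
A set of $N$ lines in $G$ has $O_\epsilon(N^{Q/(Q-1)+\epsilon})$ joints.
\end{theorem}

The exponent is optimal if the $X_i$ generate a rational form of $\g$. For abelian groups the bound is the Loomis--Whitney inequality, and for the Heisenberg group it is Theorem~\ref{thm:ST}. These two cases hold without the $\epsilon$.

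The same exponents are familiar for Lebesgue measure, from the $L^p$-improving estimates of Tao and Wright~\cite{TW} and their multilinear version by Stovall~\cite{Sto}. F\"assler, Orponen, and Pinamonti~\cite{FOP} related the Heisenberg case of those estimates to planar incidences. The continuous estimates do not directly give Theorem~\ref{thm:joints}. Nearby lines drift apart, so thickening a finite set loses a power of the thickness. For discrete inequalities of Brascamp--Lieb type for polynomial maps on integer lattices, see Johnsrude~\cite{Joh}.

\subsection{Flags}

Unitriangular groups give the following extension of Theorems~\ref{thm:ST} and~\ref{thm:P3}, which are the cases $n=3$ (up to the $\epsilon$) and $n=4$.

\begin{theorem}[Incidences of flags]\label{thm:flags}
Let $n\ge3$ and $Q=(n^3-n)/6$. Let $A$ be a finite set of complete flags $V_1\subset\dots\subset V_{n-1}$ in $\FF^n$, and let $N_i$ be the number of partial flags obtained by omitting $V_i$. Then
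\[
|A|\le C_{n,\epsilon}\Bigl(\prod_{i=1}^{n-1}N_i^{\,i(n-i)/(Q-1)}+\sum_{i=1}^{n-1}N_i\Bigr)^{1+\epsilon}.
\]
\end{theorem}

\subsection{Growth}

By the Bass--Guivarc'h formula, a ball of radius $a$ in a lattice of $G$ has about $a^Q$ elements. Our next result says that no set of $a$ coefficients gives substantially slower growth than the first $a$ integers. Counting parameters gives only $a^{\dim G}$.

\begin{corollary}\label{cor:growth}
For every $\epsilon>0$ there are $n$ and $c>0$ with the following property. If $A_1,\dots,A_m\subset\FF$ each have $a$ elements and $S=\{1\}\cup\bigcup_i\exp(A_iX_i)$, then $|S^n|\ge ca^{Q-\epsilon}$.
\end{corollary}

\subsection{Multijoints}

A \emph{monomial} $M$ is a formal iterated bracket of length at most $r$ in $m$ letters. Its \emph{degree} $\deg M\in\ZZ_{\ge0}^m$ records how often each letter occurs, and $X_M\in\g$ is its value at $X_1,\dots,X_m$. Let $\mathcal D$ be the set of vectors $\sum_{M\in\mathcal B}\deg M$, where $(X_M)_{M\in\mathcal B}$ is a basis of $\g$. The coordinates of each $q\in\mathcal D$ sum to $Q$. If $\g$ is graded by $\deg$, then $\mathcal D$ has a single element.

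\begin{theorem}[Main theorem]\label{thm:main}
Given $N_i$ lines of $G$ in direction $i$ for each $i$, the number of joints is at most
\[
C_\epsilon\Bigl(\max_{q\in\mathcal D}\prod_{i=1}^mN_i^{\,q_i/(Q-1)}+\sum_{i=1}^mN_i\Bigr)^{1+\epsilon}.
\]
\end{theorem}

Our proof gives no explicit value for $C_\epsilon$. Also, the directions of our lines are prescribed, whereas those in the Guth--Katz theorem are not. We expect that this restriction can be removed.

\begin{conjecture}
Consider $N$ cosets $\omega\exp(\FF V)$ with arbitrary directions $V\in\g_1$. There are $O_\epsilon(N^{Q/(Q-1)+\epsilon})$ points that lie on $m$ of these cosets with independent directions.
\end{conjecture}

For the Heisenberg group this is a form of Wolff's circle tangency problem; see~\cite{MO}.

\subsection{Outline}

Section~\ref{sec:ideas} is an informal account of the proof. Section~\ref{sec:dim} restates the theorem in terms of coarse dimension. Section~\ref{sec:induction} proves it when the scales of the configuration are regular, and Section~\ref{sec:scales} shows that they always are. Section~\ref{sec:proof} combines the two parts and treats the consequences and the lower bounds.

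\section{Key ideas}\label{sec:ideas}

We work over $\CC$ and study the entropy of a random joint $\omega$. Suppose that $\omega$ has entropy $\alpha_i$ given its line in direction $i$. We want to show that the total entropy is at least $\sum q_i\alpha_i$. We reveal $\omega$ gradually, by naming smaller and smaller boxes that contain it, as in the local entropy averages of Hochman and Shmerkin~\cite{HS}. The boxes are those of Nagel, Stein, and Wainger~\cite{NSW}, with a separate radius for each direction as in~\cite{TW}.

\subsection{Key idea I: shrinking one radius at a time}

A box in the Heisenberg group has sides $r_1$, $r_2$, and $r_1r_2$. Choose $r_2$ so that the joints on a line in direction $2$ are spread over the whole length of the box, and then shrink $r_1$. This refines the plane that parametrizes the lines in direction $2$. Two distant joints on one such line give two transverse directions in that plane, and each direction carries the entropy of a line in direction $1$. So this entropy is collected twice.

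In general, shrinking $r_1$ refines the normal subgroup generated by $U_1$. After a degeneration, this is a Carnot group of smaller dimension, and its homogeneous dimension is $q_1$. Moving in the other directions produces enough conjugates of $X_1$ to generate it. This sets up an induction. Lower-dimensional inputs play a similar role in the proofs of Vinogradov's mean value theorem~\cite{BDG,Woo}.

\subsection{Key idea II: paying for the directions once}

The conjugates of $X_1$ vary from point to point, so the smaller problem is of Kakeya type. We reveal the directions to a low precision, at a small cost in entropy. On every sufficiently short range of scales they can then be treated as constant. This device comes from the multilinear Kakeya inequality~\cite{BCT,Guth}.

\subsection{Key idea III: brackets regularize scales}

For this to work, most of the entropy must lie in boundedly many short ranges of scales. That is false for an arbitrary finite subset of $\CC$, whose distances may be extremely lacunary. We show that it is true for rich configurations as soon as two directions fail to commute.

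The reason is visible for points and lines in the plane. Two nearby lines determine their intersection point. So at every scale at which lines through a common point separate, the set of lines must carry enough entropy to locate that point. This can happen at only boundedly many well-separated scales.

\section{Coarse dimension}\label{sec:dim}

To avoid repeated pigeonholing, we use Hrushovski's coarse dimension in place of entropy.

\subsection{Definitions}

Take a set-theoretic universe such as $V_{\omega+\omega}$, equipped with a well-ordering, so that cardinalities and all the choices made below are definable. Pass to an ultrapower, and then to a sufficiently saturated and homogeneous elementary extension. Write $K$ for its field of complex numbers. We call its real numbers \emph{scales}. Fix an infinite integer $\xi$, and name $\xi$ and all standard complex numbers by constants. Parameter sets are always small, and juxtaposition denotes their union. The constants in $O(1)$ and $\lesssim$ are standard.

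For a definable set $S$, let $\delta(S)\in[0,\infty]$ be the standard part of $\log|S|/\log\xi$. For a finite tuple $b$ and a parameter set $C$, put
\[
\delta(b/C)=\inf\{\delta(S): b\in S,\ S\text{ definable over }C\}.
\]
This is invariant under automorphisms and decreasing in $C$. We use two standard facts; see~\cite[Section 2]{Hru} and~\cite[Section 2]{BB}.
\begin{itemize}
\item \emph{Additivity:} $\delta(bb'/C)=\delta(b/C)+\delta(b'/Cb)$.
\item \emph{Extension:} a $C$-definable set $S$ contains some $b$ with $\delta(b/C)=\delta(S)$. For any $b$ and $E$, some automorphism fixing $C$ sends $b$ to a tuple $b'$ with $\delta(b'/CE)=\delta(b/C)$.
\end{itemize}

We say that $b$ is \emph{determined} by $C$ if $\delta(b/C)=0$. This holds if $b$ has $O(\log\xi)$ possible values given $C$. Adding determined elements to a parameter set changes no dimension over it.

A \emph{copy} of $b$ over $C$ is its image $b'$ under an automorphism fixing $C$. The copy is \emph{independent} if $\delta(b'/Cb)=\delta(b/C)<\infty$. By additivity, independence is symmetric. Also, if $\delta(b/CE)=\delta(b/C)<\infty$, then $\delta(b_1/CEb_2)=\delta(b_1/Cb_2)$ for all $b_1,b_2$ determined by $Cb$.

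\subsection{Boxes}

For a vector $t$ over $K$ and a scale $s$, let $[t]_s$ be $t$ rounded to a grid of mesh $e^{-s}$.

Let $G$ be a Carnot group over $K$, let $Y_1,\dots,Y_m$ be a basis of $\g_1$, and let $s=(s_1,\dots,s_m)$ be a vector of scales. Define
\[
B(s)=\exp\Bigl\{\sum_Mz_Me^{-\ang{\deg M,s}}Y_M:|z_M|\le1\Bigr\}.
\]
A single scale $T$ stands for the vector $(T,\dots,T)$. Choose a maximal set of centers $c$ for which the translates $cB(s)$ are disjoint. For $\omega\in G$, let $[\omega]_s$ be the first center with $\omega\in cB(s)^2$.

By the Baker--Campbell--Hausdorff formula, $\log(B(s)^n)$ lies in an $O_n(1)$-dilate of the convex set $\log B(s)$. Haar measure is Lebesgue measure on $\g$, so comparing volumes gives the following.

\begin{lemma}\label{lem:box}
If $\omega\in pB(s)^{O(1)}$, then $[\omega]_s$ is determined by $p$, $s$, the group, and the basis. In particular, over these last data and $s'$, the center $[\omega]_{s'}$ determines $[\omega]_s$ whenever $s'\ge s$ coordinatewise.
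\end{lemma}

\subsection{The dimension inequality}

For $\beta\in\RR_{\ge0}^m$, put $\Phi(\beta)=\min_{q\in\mathcal D}\ang{q,\beta}$. From now on we allow $m=1$.

\begin{theorem}\label{thm:dim}
Let $G$ be a Carnot group over $\CC$ with basis $X_1,\dots,X_m$ of $\g_1$. Let $\omega\in G(K)$ satisfy $\delta(\omega/C)<\infty$, and let $\ell_i=C\cup\{\omega U_i\}$. If $\alpha_i=\delta(\omega/\ell_i)$ is positive for every $i$, then $\delta(\omega/C)\ge\Phi(\alpha)$.
\end{theorem}

\section{Configurations with regular scales}\label{sec:induction}

\subsection{Gauges}

In this section $C$ contains a nonempty countable set $\cW$ of positive infinite scales, such that for each $w\in\cW$ some element of $\cW$ is at most $w/2$. A scale is \emph{negligible} if its absolute value is at most every $w\in\cW$. We write $s\prec s'$ if $s'-s$ is positive and not negligible. A scale-valued function $s(u)$ of a standard real variable is \emph{continuous} at $u$ if, for every $w\in\cW$, we have $|s(u')-s(u)|\le w$ for all $u'$ in its domain near $u$.

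The set
\[
\cO=\{z\in K:|z|\le e^w\text{ for all }w\in\cW\}
\]
is a valuation ring. Its maximal ideal $\m$ consists of the $z$ with $|z|\le e^{-w}$ for some $w\in\cW$. Any finitely many congruences modulo $\m$ therefore hold modulo $e^{-\gamma}\cO$ for some $\gamma\in\cW$.

The groups in this section are defined over a countable field $k\subset\cO\cap C$. All nonzero elements of $k$ are units of $\cO$. If $T\prec T'$, then the box $B(T')$ for one $\cO$-basis of $\g_1(\cO)$ lies in the box $B(T)$ for any other.

\begin{definition}
Let $\ell\supset C$ and $t\in K$, with $\delta(t/\ell)<\infty$. A \emph{gauge of length $\beta>0$} for $t$ over $\ell$ is a continuous function $s$ from a full-measure subset of $(0,\beta)$ to the scales in $C$, such that for all $u<u'$ in its domain,
\begin{equation}\label{eq:gauge}
s(u)\prec s(u')\qquad\text{and}\qquad\delta\bigl([t]_{s(u')}\,/\,\ell\,[t]_{s(u)}\bigr)\ge u'-u .
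\end{equation}
\end{definition}

Suppose that these conditions hold on a set of full measure for a finite atomless measure $\mu$, with $\mu((u,u'))$ in place of $u'-u$. Composing with the quantile function of $\mu$ and discarding a null set then gives a gauge whose length is the mass of $\mu$.

We prove the next two propositions together. In both, $\omega\in G(K)$ has finite dimension over $C$, and $\ell_1,\dots,\ell_m$ are arbitrary parameter sets containing $C$.

\begin{proposition}[Fixed directions]\label{prop:fixed}
Let $Y_1,\dots,Y_m$ be a basis of $\g_1(k)$. Suppose that for each $i$,
\[
\omega\in p_i\exp(t_iY_i)B(T),
\]
where $p_i$ is definable over $\ell_i$, and $t_i$ has a gauge $s_i$ of length $\beta_i$ over $\ell_i$ with all values $\prec T$. Write $s(u)=(s_1(u_1),\dots,s_m(u_m))$ and $F(u)=\delta([\omega]_{s(u)}/C)$. Then
\[
\sup F-\inf F\ge\Phi(\beta),
\]
where $\Phi$ is formed using the basis $Y_1,\dots,Y_m$.
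\end{proposition}

\begin{proposition}[Varying directions]\label{prop:vary}
Let $V_1,\dots,V_m$ be an $\cO$-basis of $\g_1(\cO)$ such that $\inf_{w\in\cW}\delta([V_i]_w/C)=0$ for each $i$. Let $T\in C$. Suppose that for each $i$,
\[
\omega\in p_i\exp(t_iV_i)B(T),
\]
where $p_i$ and $V_i$ are definable over $\ell_i$. Suppose that a single function $s$, with all values $\prec T$, is a gauge of length $\beta$ for every $t_i$ over $\ell_i$. Then $\delta([\omega]_T/C)\ge Q\beta$. Here boxes are formed using any basis of $\g_1(k)$.
\end{proposition}

For $\dim G=1$, both statements follow from \eqref{eq:gauge}. So assume that $\dim G\ge2$, which forces $m\ge2$, and that both hold for all groups of smaller dimension.

\subsection{Fixed directions}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
By Lemma~\ref{lem:box}, $F$ is increasing in each variable. Extend it to an increasing function on $\prod(0,\beta_i)$. Such a function is differentiable almost everywhere~\cite{CC}.

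For a nonzero $n\in\ZZ^m$, consider the set of $u$ at which $\ang{n,s(u)}$ is negligible. It is relatively closed, and it meets each line in some coordinate direction at most once. So it is a null set.

Fix a point $u$ of differentiability that lies in the domain of $s$ and outside these null sets. We will find $q\in\mathcal D$ such that
\begin{equation}\label{eq:partial}
\partial_iF(u)\ge q_i\quad\text{for every }i .
\end{equation}
The derivative of $F$ in the direction $\beta$ is then at least $\Phi(\beta)$ almost everywhere. Integrating along almost every line close to the diagonal of $\prod(0,\beta_i)$ proves the proposition.

\medskip\noindent\emph{Step 1: degenerating the group.}
Put $Z_M=e^{-\ang{\deg M,s(u)}}Y_M$. List the monomials in increasing order of the weight $\ang{\deg M,s(u)}$, and choose a basis $\mathcal B$ greedily. Let $q=\sum_{M\in\mathcal B}\deg M$. Every $Y_M$ is a $k$-linear combination of basis monomials of at most its own weight. By the choice of $u$, the coefficient of $Z_{M'}$ in $Z_M$ lies in $k$ if $\deg M'=\deg M$, and in $\m$ otherwise.

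Use $(Z_M)_{M\in\mathcal B}$ as coordinates, and discard the structure constants that lie in $\m$. The result is the associated graded Lie algebra $\hat\g$ of the weight filtration. It is defined over $k$, graded by $\deg$, and generated by $Z_1,\dots,Z_m$. On points with coordinates in $\cO$, the group laws of $G$ and $\hat G$ agree modulo $\m$.

We prove \eqref{eq:partial} for $i=1$; the other cases are the same. Write $\hat G=H\rtimes G'$, where $H$ is the part of positive degree in the first letter and $G'$ is generated by $Z_2,\dots,Z_m$. Grade the Lie algebra $\mathfrak h$ by the degree in the first letter. Then $\mathfrak h_1$ is spanned by the conjugates $\Ad(G')Z_1$. The subalgebra that $\mathfrak h_1$ generates is normalized by every $Z_j$, so it is all of $\mathfrak h$. Thus $H$ is a Carnot group with homogeneous dimension $q_1$, and $\dim H<\dim G$. For a point $x$ with coordinates in $\cO$, write $x=h(x)g(x)$ in $\hat G$, with $h(x)\in H(\cO)$ and $g(x)\in G'(\cO)$.

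\medskip\noindent\emph{Step 2: restricting to a box.}
Let $c=[\omega]_{s(u)}$, $C'=Cc$, and $x=c^{-1}\omega$. The coordinates of $x$ lie in $\cO$. For each $j$, put
\[
\ell_j'=\ell_j\,c\,[t_j]_{s_j(u_j)},\qquad \tau_j=e^{s_j(u_j)}\bigl(t_j-[t_j]_{s_j(u_j)}\bigr).
\]
The elements of $B(T)$ have coordinates in $\m$. Hence
\begin{equation}\label{eq:line}
x\equiv y_j\exp(\tau_jZ_j)\pmod\m
\end{equation}
for some $y_j$ that is definable over $\ell_j'$ and has coordinates in $\cO$. By Lemma~\ref{lem:box}, $c$ is determined by $\ell_j[t_j]_{s_j(u_j)}$. So
\begin{equation}\label{eq:shift}
v\mapsto s_j(u_j+v)-s_j(u_j)
\end{equation}
is a gauge for $\tau_j$ over $\ell_j'$. (Its values are definable over $C$, and we regard them as elements of $C$.) Since $s_j$ is continuous at $u_j$, it follows that $\delta([\tau_j]_w/\ell_j')>0$ for every $w\in\cW$. Therefore independent copies of $\tau_j$ over $\ell_j'$ are distinct modulo $\m$.

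\medskip\noindent\emph{Step 3: producing conjugates.}
Denote reduction modulo $\m$ by a bar. Let $R$ be the set of those reductions of copies of $x$ over $C'$ that lie in the coset $\bar x\bar G'$. By Step 2 and homogeneity, for each $z\in R$ and each $j\ne1$, the line through $z$ in direction $j$ contains infinitely many points of $R$. So the Zariski closure of $R$ is invariant under right multiplication by the one-parameter subgroups that generate $\bar G'$. It is therefore all of $\bar x\bar G'$.

Consequently there are copies $x^1,\dots,x^n$ of $x$ over $C'$ such that $h(x^l)\equiv h(x)$ for each $l$, and such that the vectors $\Ad(g(x^l))Z_1$ form an $\cO$-basis of $\mathfrak h_1(\cO)$. Let $\ell^l,y^l,\tau^l$ be the corresponding copies of $\ell_1',y_1,\tau_1$, and put $V^l=\Ad(g(y^l))Z_1$. By \eqref{eq:line},
\begin{equation}\label{eq:Hline}
h(x)\equiv h(y^l)\exp(\tau^lV^l)\quad\text{and}\quad V^l\equiv\Ad(g(x^l))Z_1\pmod\m .
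\end{equation}
The function \eqref{eq:shift} with $j=1$ is a gauge for every $\tau^l$ over $\ell^l$.

If $u'>u$ in every coordinate, then $C'[\omega]_{s(u')}$ determines $[x]_w$ for all sufficiently small $w\in\cW$. Hence $\delta([V^l]_w/C')\le F(u')-F(u)$ for all sufficiently small $w$. This difference tends to zero as $u'\to u$.

\medskip\noindent\emph{Step 4: applying the induction hypothesis.}
Choose $\gamma\in\cW$ such that the congruences of Step 1 and \eqref{eq:Hline} hold modulo $e^{-\gamma}\cO$. Take $0<\eta'<\eta$ in the domain of \eqref{eq:shift} for $j=1$, and let $T'\prec T''$ be its values at these points. If $\eta$ is small, then $rT''\le\gamma$. By Step 3, Proposition~\ref{prop:vary} applies to $h(x)\in H$ over $C'$, and it gives
\[
\delta([h(x)]_{T'}/C')\ge q_1\eta' .
\]

Let $\Gamma$ be the set of points of $\hat G$ whose coordinates of degree $d$ in the first letter lie in $e^{-dT''}\cO$, for every $d\ge0$. This is a subgroup. It contains $G'(\cO)$ and every point with coordinates in $e^{-\gamma}\cO$. It also contains $B(s(u+\eta e_1))$. Thus, if $x'=c^{-1}[\omega]_{s(u+\eta e_1)}$, then $x\in x'\Gamma$ in $\hat G$. It follows that $h(x)\in h(x')(\Gamma\cap H)$.

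The set $\Gamma\cap H$ lies in the box $B(T')$ of $H$. So $C'x'$ determines $[h(x)]_{T'}$, and
\[
F(u+\eta e_1)-F(u)=\delta(x'/C')\ge q_1\eta' .
\]
Letting $\eta'\to\eta$ and then $\eta\to0$ proves \eqref{eq:partial}.
\end{proof}

\subsection{Varying directions}

\begin{proof}[Proof of Proposition~\ref{prop:vary}]
Fix $\epsilon>0$. Choose $w\in\cW$ such that $b=([V_i]_w)_i$ has $\delta(b/C)\le\epsilon$.

We first approximate the $V_i$ by constant directions. Among the coordinates of $b$, choose a maximal set whose residues are algebraically independent over $\bar k$. Together with $k$, these generate a subfield of $\cO$. Its algebraic closure $k'$ in $K$ also lies in $\cO$, and the elements of $k'$ are determined by $Cb$. The reduction of $k'$ is algebraically closed, so it contains the residues of all coordinates of the $V_i$. Hence there are a basis $Y_1,\dots,Y_m$ of $\g_1(k')$ and $\gamma\in\cW$ with $Y_i\equiv V_i$ modulo $e^{-\gamma}\cO$.

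Now add $b$ and $k'$ to $C$ and to each $\ell_i$. By additivity, the dimension in \eqref{eq:gauge} for $t_i$ drops by $f_i(u)-f_i(u')$, where $f_i(u)=\delta(b/\ell_i[t_i]_{s(u)})$ is computed with the original $\ell_i$. Each $f_i$ is decreasing, with values in $[0,\epsilon]$. The new dimensions are nonnegative and additive over adjacent intervals. So \eqref{eq:gauge} now holds, for every $i$, with the measure of density $\max(0,1+\sum_if_i')$. After reparametrizing, we have a common gauge $s$ of length at least $\beta-m\epsilon$.

By continuity and the Vitali covering theorem, there are finitely many disjoint intervals $[u,u']$, of total length at least $\beta-(m+1)\epsilon$, on each of which $s(u')-s(u)\le\gamma/2r$. Consider one of them. Put $a_i=[t_i]_{s(u)}$ and $\tau_i=t_i-a_i$. The component in $\g_j$ of the logarithm of $\exp(-\tau_iY_i)\exp(\tau_iV_i)$ lies in $\tau_i^je^{-\gamma}\g_j(\cO)$. So this element belongs to $B(s(u'))$, and
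\[
\omega\in\bigl(p_i\exp(a_iV_i)\exp(-a_iY_i)\bigr)\exp(t_iY_i)\,B\bigl(s(u')\bigr)^2 .
\]

We apply Proposition~\ref{prop:fixed} with the basis $Y_1,\dots,Y_m$, the parameter sets $\ell_ia_i$, and the gauge restricted to $(u,u')$. Its error box may be taken at a scale that differs negligibly from $s(u')$. Since $\Phi(1,\dots,1)=Q$, we obtain
\[
\delta([\omega]_{s(u')}/C)-\delta([\omega]_{s(u)}/C)\ge Q(u'-u).
\]
Summing over the intervals gives $\delta([\omega]_T/C)\ge Q(\beta-(m+1)\epsilon)$. The same bound holds over the original, smaller set $C$. Let $\epsilon\to0$.
\end{proof}

\section{Regularity of scales}\label{sec:scales}

We return to the setting of Theorem~\ref{thm:dim}. Fix a $C$-definable set $A\ni\omega$ with $\delta(A)<\infty$. Let $x_1,\dots,x_m$ be the coordinates of the component of $\log\omega$ in $\g_1$. Then $x_i$ is definable over $\ell_j$ for $j\ne i$, and $\delta(x_i/\ell_i)=\alpha_i$.

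Call $i$ and $j$ \emph{adjacent} if $[X_i,X_j]\ne0$. In this section we assume that $m\ge2$ and that the resulting graph is connected.

\subsection{Cells}

\begin{lemma}\label{lem:cells}
Let $x=x_i$. For $u\in[0,1]$ there are a \emph{cell} $I(u)$, definable over $Cx$, and a scale $\sigma(u)$, definable over $CI(u)$, with the following properties.
\begin{enumerate}[(a)]
\item If $u<u'$, then $I(u)$ is definable over $CI(u')$, $\sigma(u)\le\sigma(u')$, and $\delta(I(u')/CI(u))\lesssim u'-u$. The set $C$ determines $I(0)$, and $CI(1)$ determines $x$.
\item The point $x$ is within $O(e^{-\sigma(u)})$ of a \emph{center} that is definable over $CI(u)$.
\item If $|x-\zeta|\lesssim\rho\lesssim e^{-\sigma(u)}$, then $C\zeta\rho$ determines $I(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enclose $x_i(A)$ in a square of side $L$. Parametrize the square by the Hilbert curve, which maps each interval $[j4^{-n},(j+1)4^{-n}]$ onto a dyadic subsquare of side $2^{-n}L$. Choose one preimage for each point of $x_i(A)$. Group the preimages, in order, into blocks of size $2^{\lfloor(1-u)\log_2|A|\rfloor}$, where the last block may be smaller. Cut $[0,1]$ midway between consecutive blocks. Let $I(u)$ be the interval that contains the preimage of $x$, and define $\sigma(u)$ by $e^{-\sigma(u)}=L|I(u)|^{1/2}$.

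Parts (a) and (b) are immediate. For (c), a disc of radius $O(\rho)$ meets $O(1)$ dyadic squares of side comparable to $\rho$. The parameter interval of each such square meets $O(1)$ cells of length $\gtrsim(\rho/L)^2$.
\end{proof}

Write $I_i$ and $\sigma_i$ for these objects, and put $P_i(u)=\delta(I_i(u)/\ell_i)$. The function $P_i$ is Lipschitz and increases from $0$ to $\alpha_i$. An interval $(u,u')$ is \emph{$i$-active} if $P_i(u')>P_i(u)$, and its \emph{width} is $\sigma_i(u')-\sigma_i(u)$. By (b) and (c), the width of an active interval is infinite.

Suppose that $i$ and $j$ are adjacent, and write $x=x_i$ and $y=x_j$. There is a polynomial $z$ on $G$ such that right multiplication by $\exp(tX_i)$ adds $ty$ to $z$, while right multiplication by $\exp(tX_j)$ preserves $z$. To find it, choose a linear form on $\g_2$ that takes the value $-1$ on $[X_i,X_j]$, and let $\zeta$ be the corresponding coordinate on $G$. The two multiplications add $t(y/2+L_1)$ and $t(-x/2+L_2)$ to $\zeta$, where $L_1,L_2$ are linear in the remaining $x_l$. So we can take $z=\zeta+xy/2-L_1x-L_2y$.

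Thus the point $(x,z)$ is definable over $\ell_j$, and the line of slope $y$ through this point is definable over $\ell_i$.

\subsection{Few separated scales}

\begin{lemma}\label{lem:few}
Let $i$ and $j$ be adjacent. Let $(u,u')$ be $i$-active, with width $w$ and with $\epsilon=P_i(u')-P_i(u)$. Suppose that $(v_0,v_0'),\dots,(v_n,v_n')$ are successive $j$-active intervals with $\sigma_j(v_{l+1})-\sigma_j(v_l')\ge w$ for every $l<n$. Then $n\epsilon\le\delta(\omega/C)$.
\end{lemma}

\begin{proof}
Let $D=CI_i(u)$, let $x_0$ be the center of $I_i(u)$, and let $R=e^{-\sigma_i(u)}$. The vector
\[
g=\bigl(y,\ (z+y(x_0-x))/R\bigr)
\]
is definable over $\ell_iD$. Put $c_l=(I_j(v_l),[g]_{\sigma_j(v_l)})$. Over $D$, the tuple $c_{l+1}$ determines $c_l$, and $\omega$ determines $c_n$. So it suffices to show that $\delta(c_{l+1}/Dc_l)\ge\epsilon$ for every $l<n$.

We claim that some copy $\omega'$ of $\omega$ over $\ell_jI_j(v_l)$ has $|y'-y|\ge e^{-\sigma_j(v_l')}$. Take two independent copies, and let $\rho$ be the smaller of their two values of $e^{-\sigma_j(v_l')}$. If their $y$-coordinates were within $\rho$, then by Lemma~\ref{lem:cells}(c) the copy that attains $\rho$ would determine the cell $I_j(v_l')$ of the other. This is impossible, since $(v_l,v_l')$ is active. An automorphism that sends the copy attaining $\rho$ to $\omega$ proves the claim.

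The copy $\omega'$ has the same $x$ and $z$ as $\omega$. So its vector $g'$ satisfies
\[
g'-g=(y'-y)\bigl(1,\ (x_0-x)/R\bigr).
\]
Hence $|g'-g|\lesssim e^{-\sigma_j(v_l)}$, and $Dg'$ determines $c_l$.

Now replace $g$ by $[g]_{\sigma_j(v_{l+1})}$ in this identity, and divide the second coordinate by the first. This computes $x$ from $Dg'c_{l+1}$ with an error of order at most
\[
R\,e^{-\sigma_j(v_{l+1})}/|y'-y|\ \le\ Re^{-w}\ =\ e^{-\sigma_i(u')}.
\]
The same data give the left side up to a constant factor. By Lemma~\ref{lem:cells}(c), they determine $I_i(u')$. Since $\omega'$ is a copy of $\omega$ over $Cx$, we conclude that
\[
\epsilon\le\delta(I_i(u')/Dg)=\delta(I_i(u')/Dg')\le\delta(c_{l+1}/Dg')\le\delta(c_{l+1}/Dc_l).\qedhere
\]
\end{proof}

\begin{lemma}[Continuity]\label{lem:cont}
There is a set $\cW$ as in Section~\ref{sec:induction}, whose elements are determined by every $\ell_i$, with the following properties for each $i$. No $i$-active interval has negligible width, and $\sigma_i$ is continuous $dP_i$-almost everywhere.
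\end{lemma}

\begin{proof}
Call $v$ \emph{$j$-regular} if every interval with $v$ as an endpoint is $j$-active. Almost every point for $dP_j$ is $j$-regular. Let $\cW_i$ be the countable set of widths of $i$-active intervals with rational endpoints. Every active interval contains such an interval.

Let $i$ and $j$ be adjacent, let $w\in\cW_i$, and let $n$ be a standard positive integer. Only finitely many $j$-regular points $v$ satisfy $\sigma_j(v+\eta)-\sigma_j(v-\eta)>w/n$ for all $\eta>0$. Otherwise we could take arbitrarily many such points, choose an active interval strictly between each consecutive pair, and keep every $n$-th interval, contradicting Lemma~\ref{lem:few}.

In particular, some element of $\cW_j$ is at most $w/n$. By connectedness, this last statement holds for all pairs $i,j$. So all the sets $\cW_i$ define the same negligible scales, and each has all the required properties except possibly that of being determined.

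Fix adjacent $i,j$ and $w\in\cW_i$. Choose $w'\in\cW_j$ and $w''\in\cW_i$ with $w''\le w'\le w$. All widths belong to a $C$-definable set of size $O(|A|^2)$, namely the set of differences of scales of cells. Number this set in increasing order. Let $w^*$ be its element in $[w'',w]$ whose index is divisible by the highest power of two.

Then $w^*$ is definable over $Cx_i$. Its index is also the nearest multiple of some power of two on one side of the index of $w'$. So it has $O(\log|A|)$ possible values given $Cx_j$. Every $\ell_l$ defines $x_i$ or $x_j$, and hence determines $w^*$. Take $\cW=\{w^*:w\in\cW_i\}$.
\end{proof}

We add $\cW$ to $C$ and keep the same cells. This changes no dimension over any $\ell_i$, and it does not increase $\delta(\omega/C)$.

\subsection{The scales are locally constant}

The scale $\sigma_j(v)$ depends on $\omega$, whereas the values of a gauge must lie in $C$. The next lemma lets us reveal the scales in a short range without losing dimension along the line.

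\begin{lemma}\label{lem:const}
For every $j$ and $\epsilon>0$, there are $w\in\cW$ and a measure $\mu\le dP_j$ of mass at least $\alpha_j-\epsilon$, such that the following holds for $\mu$-almost every $v$. If $v_0<v$ and $\sigma_j(v)-\sigma_j(v_0)\le w$, then $\ell_jI_j(v_0)$ determines $\lfloor\sigma_j(v)/w'\rfloor$ for every $w'\in\cW$.
\end{lemma}

\begin{proof}
Write $\rho\approx\rho'$ if $\log(\rho/\rho')$ is negligible. Let $i$ be adjacent to $j$, and use the coordinates $x,y,z$ above. Choose an $i$-regular point $u$ at which $\sigma_i$ is continuous. Choose $u'>u$ so close to $u$ that $D=I_i(u')$ has $\delta(D/CI_i(u))\le\epsilon$. Let $R=e^{-\sigma_i(u)}$, let $x_0$ be the center of $D$, and choose $w\in\cW$ with $2w\le\sigma_i(u')-\sigma_i(u)$. Then $|x-x_0|\lesssim Re^{-2w}$.

Let $\tilde\omega$ be an independent copy of $\omega$ over $\ell_iI_i(u)$, and mark its data with a tilde. We claim that $|\tilde x-x|\approx R$. The upper bound is Lemma~\ref{lem:cells}(b). Suppose that $|\tilde x-x|\le Re^{-w'}$ for some $w'\in\cW$. By continuity and Lemma~\ref{lem:cells}(c), $\tilde\omega$ would then determine $I_i(u'')$ over $C$ for some $u''>u$. This contradicts regularity. It follows also that $|\tilde x-x_0|\approx R$.

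Since $\tilde y=y$, the points $\omega$ and $\tilde\omega$ have the same cells $I_j$. Let $\mu$ be the Stieltjes measure of the function $v\mapsto\delta(I_j(v)/\tilde\ell_jD)$. Then $\mu\le dP_j$. As $\tilde\ell_j$ defines $I_i(u)$, the mass of $\mu$ is at least $\alpha_j-\epsilon$.

Let $v$ be a point of continuity of $\sigma_j$ such that $\mu((v,v'))>0$ for all $v'>v$. Almost every $v$ is of this kind. Let $\omega'$ be an independent copy of $\tilde\omega$ over $\tilde\ell_jDI_j(v)$. The argument just given shows that $|y'-y|\approx e^{-\sigma_j(v)}$.

Consider the function $\psi=z+y(x_0-x)$ on $G$, which is definable over $CD$. It is constant on lines in direction $i$, so $\psi(\tilde\omega)=\psi(\omega)$. Moreover,
\[
\rho:=|\psi(\omega')-\psi(\tilde\omega)|=|y'-y|\,|x_0-\tilde x|\approx Re^{-\sigma_j(v)}.
\]
Let $n(\zeta,t)$ be the number of points of $A$ at which $\psi$ is within $t$ of $\zeta$. The discs of radius $\rho/3$ about $\psi(\omega')$ and $\psi(\tilde\omega)$ are disjoint. So one of these two centers $\zeta$ satisfies
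\[
n(\zeta,2\rho)\ge2n(\zeta,\rho/3).
\]
The points $\omega'$ and $\tilde\omega$ are copies of each other over $CDI_j(v)$. Hence this inequality holds at $\zeta=\psi(\omega)$ for some $\rho\approx Re^{-\sigma_j(v)}$, which we now fix.

Let $y_0$ be the center of $I_j(v_0)$. The number $\psi_0=z+y_0(x_0-x)$ is definable over $\ell_jI_j(v_0)$, as are $D$ and $R$. We have
\[
|\psi(\omega)-\psi_0|\lesssim e^{-\sigma_j(v_0)}Re^{-2w}\le Re^{-\sigma_j(v)}e^{-w},
\]
which is infinitely smaller than $\rho$. Therefore $n(\psi_0,3\rho)\ge2n(\psi_0,\rho/4)>0$. This can hold for only $O(\log|A|)$ values of $\lfloor\log\rho\rfloor$. So $\ell_jI_j(v_0)$ determines $\log R-\lfloor\log\rho\rfloor$, and this scale differs negligibly from $\sigma_j(v)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The dimension inequality}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
We use induction on $m$. The case $m=1$ is trivial.

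Suppose first that the graph of adjacent directions is disconnected. The directions in one component generate a normal Carnot subgroup $G_0$, and the other directions generate the Carnot group $G/G_0$. Apply the induction hypothesis to $\omega G_0$ over $C$. Apply it also to $c^{-1}\omega\in G_0$ over $C\cup\{\omega G_0\}$, where $c$ is a definable representative of $\omega G_0$. In both cases, the dimension in direction $i$ is at least $\delta(x_i/\ell_i)=\alpha_i$. Monomial bases for $G_0$ and $G/G_0$ together form a monomial basis for $G$. So adding the two inequalities proves the theorem.

Now suppose that the graph is connected, so that Section~\ref{sec:scales} applies. Fix $\epsilon>0$. For each $i$, Lemma~\ref{lem:const} gives $w_i\in\cW$ and a measure $\mu_i\le dP_i$ of mass at least $(1-\epsilon)\alpha_i$. By Lemma~\ref{lem:cont}, finitely many disjoint intervals of width at most $w_i$ carry mass at least $(1-2\epsilon)\alpha_i$. Take $n$ large and subdivide them. We obtain, for each $i$, successive disjoint intervals
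\[
J_{i,l}=(v_{i,l},v'_{i,l}),\qquad 1\le l\le(1-3\epsilon)n,
\]
each of width at most $w_i$ and of $\mu_i$-measure $\alpha_i/n$.

Let $E_l$ be the tuple consisting of the cells $I_i(v_{i,l})$ and the center $[\omega]_s$, where $s_i=\sigma_i(v_{i,l})$. Define $E_l'$ in the same way from the right endpoints. Over $C$, each term of $E_1,E_1',E_2,E_2',\dots,\omega$ determines the preceding ones. It therefore suffices to prove that
\begin{equation}\label{eq:window}
\delta(E_l'/CE_l)\ge\Phi(\alpha)/n
\end{equation}
for each $l$. We then sum over $l$, let $n\to\infty$, and let $\epsilon\to0$.

Fix $l$. Let $S_i$ be the set of $v\in J_{i,l}$ that are $i$-regular, are points of continuity of $\sigma_i$, and satisfy Lemma~\ref{lem:const}. It has full $\mu_i$-measure in $J_{i,l}$. Let $C_1$ be obtained from $C$ by adding all the cells $I_i(v_{i,l})$ and all the integers $\lfloor\sigma_i(v)/w'\rfloor$ with $v\in S_i$ and $w'\in\cW$. For each $j$, the set $\ell_jI_j(v_{j,l})$ determines all of $C_1$. For the data with $i=j$ this is Lemma~\ref{lem:const}, and the remaining data are definable over $\ell_j$.

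By extension and homogeneity, the family $(\sigma_i(v))_{i,\,v\in S_i}$ has a copy $(s_i(v))$ over $C_1$ whose addition to $C_1$ does not change the dimension of $\omega$. Let $C_2$ be the enlarged set. Each difference $s_i(v)-\sigma_i(v)$ is negligible. So $s_i$ is continuous on $S_i$, and for $v<v'$ in $S_i$ we have
\[
\sigma_i(v_{i,l})\prec s_i(v)\prec s_i(v')\prec\sigma_i(v'_{i,l}).
\]

Suppose that $v<a<b<v'$. By regularity and Lemma~\ref{lem:cells}, over $C_2$ the cell $I_i(a)$ determines $[x_i]_{s_i(v)}$, and $[x_i]_{s_i(v')}$ determines $I_i(b)$. Thus
\[
\delta\bigl([x_i]_{s_i(v')}\,/\,\ell_iC_2[x_i]_{s_i(v)}\bigr)\ge\delta\bigl(I_i(b)/\ell_iC_2I_i(a)\bigr)=P_i(b)-P_i(a)\ge\mu_i((a,b)).
\]
Let $a\to v$ and $b\to v'$. After reparametrizing, $s_i$ is a gauge of length $\alpha_i/n$ for $x_i$ over $\ell_iC_2$.

We have $\omega=p_i\exp(x_iX_i)$ with $p_i$ definable over $\ell_i$. So Proposition~\ref{prop:fixed} applies over $C_2$, with $T$ arbitrarily large and with $k$ a countable subfield of $\CC$. Over $C_2$, each center $[\omega]_{s(u)}$ determines $E_l$ and is determined by $E_l'$. Hence
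\[
\Phi(\alpha/n)\le\sup F-\inf F\le\delta(E_l'/C_2E_l)\le\delta(E_l'/CE_l),
\]
which is \eqref{eq:window}.
\end{proof}

\subsection{Counting joints}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $\epsilon>0$, and take a sequence of counterexamples with constants tending to infinity. The group and these configurations are defined over a countable subfield of $\FF$, which we embed in $\CC$.

Let $A$ be the set of joints in the ultrapower, and let $\xi=|A|$. Let $C$ consist of $A$ and the $m$ sets of lines, and let $n_i$ be the coarse dimension of the $i$-th set. By assumption, $n_i<1$ for each $i$, and $\ang{q,n}<Q-1$ for each $q\in\mathcal D$.

Choose $\omega\in A$ with $\delta(\omega/C)=1$. By additivity, $\alpha_i\ge1-n_i>0$. Theorem~\ref{thm:dim} now gives $1\ge\min_q(Q-\ang{q,n})>1$, a contradiction.
\end{proof}

Theorem~\ref{thm:joints} is the case $N_i\le N$.

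\begin{proof}[Proof of Theorem~\ref{thm:flags}]
Choose a generic basis of $\FF^n$. Each flag in $A$ is then represented by a unique lower unitriangular matrix, whose first $i$ columns span $V_i$. These matrices form a Carnot group, with the matrix units $X_i=E_{i+1,i}$ as generators. Two flags agree outside $V_i$ exactly when their matrices lie in the same coset of $U_i$.

The Lie algebra is graded by $\deg$, and $E_{b,a}$ has degree $e_a+\dots+e_{b-1}$ for $a<b$. So $\mathcal D$ has the single element given by $q_i=i(n-i)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
We may assume that $|S^n|\le a^Q$. Then $|S^{j+1}|\le a^{Q/n}|S^j|$ for some $j<n$. Every line that meets $S^j$ contains at least $a$ points of $S^{j+1}$. So all points of $S^j$ are joints of a set of at most $ma^{Q/n-1}|S^j|$ lines. Apply Theorem~\ref{thm:joints} with a sufficiently small loss in the exponent, and take $n$ large. This gives $|S^j|\ge ca^{Q-\epsilon}$.
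\end{proof}

\subsection{Lower bounds}

Suppose that the $X_i$ generate a rational form of $\g$. Let $D$ be a common denominator for the Baker--Campbell--Hausdorff coefficients of length at most $r$, and let $\Lambda$ be the lattice spanned by the vectors $DX_M$. Then $\exp\Lambda$ is a group. For positive integers $a_1,\dots,a_m$, put
\[
A=\exp\Bigl(\Lambda\cap\Bigl\{\sum_Mz_Ma^{\deg M}X_M:-D\le z_M\le D\Bigr\}\Bigr).
\]
The convex set in this formula contains generators of $\Lambda$. So $|A|$ is comparable to its volume, and hence to $\max_{q\in\mathcal D}a^q$.

The products $\omega\exp(DtX_i)$ with $\omega\in A$ and $t\in\{1,\dots,a_i\}$ correspond to lattice points in a bounded dilate of the same convex set. Thus $A$ is covered by $N_i\lesssim|A|/a_i$ lines in direction $i$.

If the $a_i$ are all equal, or if $\mathcal D$ has one element, it follows that $|A|\gtrsim\prod_iN_i^{q_i/(Q-1)}$ for every $q\in\mathcal D$. So the exponent in Theorem~\ref{thm:joints} is optimal for these groups. The main term of Theorem~\ref{thm:flags} is attained, up to a constant factor, for every choice of $a_1,\dots,a_{n-1}$.

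\end{document}
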